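\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbf H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\m}{\mathsf m}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Wave turbulence past the divergence of the tree expansion]{The onset of wave turbulence on generic tori, past the divergence of the tree expansion}
\author{Claude}
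\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation with random data on a generic rectangular torus of size $L$ and dimension $d\ge3$, when the strength $\alpha$ of the nonlinearity is below $1/L$. In this regime the prediction of the wave kinetic equation was known to hold until time $L/\alpha$, when the Feynman tree expansion stops converging. We extend it to polynomially longer times. For $d=3,4$ and every scaling law $\alpha=L^{-\gamma}$ with $1<\gamma<d/2$, we reach $L^{1/2}\alpha^{-3/2}$, up to an arbitrarily small power of $L$. The proof resums the divergent interactions, and bounds the remaining terms by Gaussian concentration instead of diagram counting.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The kinetic equation}
Wave turbulence theory predicts that the mean energy spectrum of a large system of weakly interacting waves obeys a closed kinetic equation. This paper asks for how long that prediction can be justified when the interaction is very weak compared with the size of the system. The model is
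\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu-\Delta_\beta u=-\lambda^2|u|^2u,\qquad x\in\mathbb T_L^d=(\R/L\Z)^d,\qquad \Delta_\beta=\frac1{2\pi}\sum_{j=1}^d\beta_j\partial_j^2,
\end{equation}
with $d\ge3$ and $\beta\in[1,2]^d$. Put $e(x)=e^{2\pi ix}$, $\Z_L=L^{-1}\Z$ and $Q(k)=\sum_j\beta_j(k^j)^2$, and write
\[
u(t,x)=L^{-d}\sum_{k\in\Z_L^d}a_k(t)\,e(k\cdot x+tQ(k)),\qquad a_k(0)=\sqrt{\phi(k)}\,\zeta_k .
\]
Here $\phi\ge0$ is a Schwartz function. The $\zeta_k$ are independent, and are either all uniform on the unit circle or all standard complex Gaussians. The strength of the nonlinearity and the kinetic time are
\[
\alpha=\lambda^2L^{-d},\qquad \tau=\frac1{2\alpha^2}.
\]
Given $k,k_1,k_3$, let $k_2=k_1+k_3-k$, $\phi_0=\phi(k)$, $\phi_i=\phi(k_i)$, and
\[
\Omega=Q(k)-Q(k_1)+Q(k_2)-Q(k_3),\qquad
W_\phi=\phi_1\phi_2\phi_3-\phi_0\phi_2\phi_3+\phi_0\phi_1\phi_3-\phi_0\phi_1\phi_2 .
\]
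The wave kinetic equation is $\partial_t\rho=\tau^{-1}\mathcal T(\rho)$, with $\mathcal T(\phi)(k)=\int W_\phi\,\delta(\Omega)\,dk_1dk_3$. For $t\ll\tau$ it predicts
\begin{equation}\label{onset}
\E\big[|a_k(t)|^2\mathbf 1_E\big]=\phi(k)+\frac t\tau\,\mathcal T(\phi)(k)+O_{\ell^\infty}\Big(L^{-\theta}\frac t\tau\Big)
\end{equation}
for some $\theta>0$, where $E$ is an event of overwhelming probability on which the solution exists.

\subsection{Background}
After the work of Lukkarinen and Spohn \cite{LuSp} at equilibrium, Buckmaster, Germain, Hani and Shatah \cite{BGHS} proved \eqref{onset} for generic $\beta$, on a time interval shorter than $\sqrt\tau$. Collot and Germain \cite{CG1} and Deng and Hani \cite{DH1} came within a small power of $\tau$ for particular scaling laws $\alpha=L^{-\gamma}$. Deng and Hani then derived the kinetic equation on the time scale $\tau$ for all $0<\gamma\le1$, and eventually over its whole lifespan \cite{DH2,DH3,DH4}.

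On a generic torus, quasi-resonances dominate exact resonances until time $L^d$. The range of scaling laws compatible with a kinetic limit is therefore $\gamma<d/2$, see \cite{DH5}. For $\gamma>1$, the best result we know is that of \cite{DH1}: up to small powers of $L$, formula \eqref{onset} holds for
\begin{equation}\label{DHtime}
t\ll\min\{L/\alpha,\ L^d\}.
\end{equation}
The same paper shows that the tree expansion is not absolutely convergent beyond $L/\alpha$, and leaves longer times open. For generic \emph{non-rectangular} tori the obstruction is absent, and Collot and Germain \cite{CG2} control the solution almost until $\min\{\tau,L^d\}$. Their result does not apply to \eqref{NLS}.

Several ideas used below come from elsewhere. The plan of constructing a very accurate approximate solution and proving its stability is that of \cite{CG1,DH1}. Inductive stochastic estimates based on a Poincar\'e inequality were introduced for singular SPDEs by Linares, Otto, Tempelmayr and Tsatsoulis \cite{LOTT}. Black, Drogin and Hern\'andez \cite{BDH} used the noncommutative Khintchine inequality to avoid diagrams for the linear random Schr\"odinger equation. The tensor estimate we need is a simple case of that of Deng, Nahmod and Yue \cite{DNY}; see also \cite{Ka}. Finally, our resummation is a version of the random phase approximation \cite{BP}, that is, the inversion of the linearized Hartree equation around a homogeneous state, as in \cite{LeSa}.

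\subsection{The difficulties of the problem}
Three obstacles appear after time $L/\alpha$.
\begin{enumerate}[(a),leftmargin=*]
\item If the momentum exchanged in an interaction is parallel to a coordinate axis, then about $L^{d-1}$ modes resonate exactly, whatever $\beta$ is. A chain of such \emph{axial} interactions costs $\alpha t/L$ per link. We collect these interactions into $d$ one-dimensional potentials, and solve their linearized dynamics exactly.
\item The resummed terms are still very sensitive to the data in a few directions, so that a direct use of the Poincar\'e inequality loses too much. We separate the direct dependence on the data from the dependence through the potentials. The latter is compared with the effect of independent Gaussian potentials.
\item The potentials act back on themselves through the other interactions. Operator bounds alone give this feedback the size $\alpha^2t^{3/2}/L$. A cancellation reduces it to $\alpha^3t^2/L$, plus a term which is no larger when $\gamma\le d/2$.
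\end{enumerate}

\subsection{The main result}
We state here the three-dimensional case. All dimensions $d\geq3$ are covered by Theorem \ref{general}.

\begin{theorem}\label{intro}
Let $d=3$ and $0<\delta<1$. For almost every $\beta$ there is $\theta>0$ such that, if $1\le\lambda\le L^{1-\delta}$, then \eqref{onset} holds for
\[
L^\delta\le t\le L^{-\delta}\min\Big\{\frac{L^5}{\lambda^3},\ \frac{L^{17/4}}{\lambda^2},\ L^3\Big\}.
\]
\end{theorem}

For these $\lambda$, the time reached in \cite{BGHS} is at most $L^{69/26}/\lambda^2$, and \eqref{DHtime} is $\min\{L^4/\lambda^2,L^3\}$. We therefore gain a power of $L$ for every scaling law $\gamma>1$ for which the natural limit $L^3$ had not been reached. In the range $1<\gamma<3/2$, the minimum above is $L^5/\lambda^3$, the geometric mean of the previous record and of the kinetic time.

The theorem does not reach $\tau$. A formal computation in Section \ref{formal} suggests that an instability can set in at time $L^5/\lambda^3$, but we do not prove that this time is optimal.

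The proof has four components.
\begin{enumerate}[(1),leftmargin=*]
\item Section \ref{expansion}: a resummed iteration, and its reduction to time-independent objects.
\item Section \ref{bounds}: bounds on these objects, by induction on their degree.
\item Section \ref{stability}: stability of the approximate solution.
\item Section \ref{numbers}: lattice point estimates away from the axes.
\end{enumerate}
They are assembled in Section \ref{proof}.

\subsection{Notations}
Coordinates of wave numbers carry superscripts, and $|k|=\max_j|k^j|$. Vectors have the unnormalized $\ell^2$ norm. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\HS}$ the Hilbert--Schmidt norm. A \emph{diagonal} of a matrix is a set of entries $(m+r,m)$ with $r$ fixed. Derivatives are real derivatives.

We choose a large number $A$ depending on $d$, then a large integer $N$, and then a small $\kappa>0$, both depending on $d$ and $\delta$. The letter $C_0$ denotes constants depending only on $d$, and $C_N$ constants depending only on $d$ and $N$. We require $C_N\kappa\le\delta/10$. For a random variable $X$ and a number $Y$,
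\[
X\prec Y\quad\text{means}\quad \|X\|_{L^p(\mathbb P)}\lesssim_p L^{C_N\kappa}\,Y\ \text{ for every }p<\infty .
\]
By H\"older's inequality such bounds can be multiplied. Throughout, $L$ is large.

\section{The general result}

\subsection{The approximation theorem}
\begin{theorem}\label{general}
Let $d\ge3$, $0<\delta<1$, and let $\phi\geq0$ be a Schwartz function. For almost every $\beta\in[1,2]^d$ there is $\theta>0$ with the following property. Suppose $L^{-d}\le\alpha\le L^{-1-\delta}$, and put
\[
T_*=L^{-\delta}\min\big\{L^{1/2}\alpha^{-3/2},\ L^{(d+2)/4}\alpha^{-1},\ L^4,\ L^d\big\}.
\]
Let $E$ be the event that \eqref{NLS} has a smooth solution on $[0,T_*]$. Then $\mathbb P(E^c)\lesssim_M L^{-M}$ for every $M$, and \eqref{onset} holds for $L^\delta\le t\le T_*$.
\end{theorem}

This improves on \eqref{DHtime} for $1<\gamma<\min\{d-1,3\}$. The first term of the minimum is the smallest when $\gamma\le\min\{d/2,7/3\}$.

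We use two earlier results, stated in our normalization. Both hold for almost every $\beta$ and all $0<\delta'<1$, with some $\theta>0$.
\begin{enumerate}[(A),leftmargin=*]
\item \cite[Theorem 1.3]{DH1}. If $\alpha\le L^{-1-\delta'}$, then with overwhelming probability the solution exists until time $T'=L^{-\delta'}\min\{L/\alpha,L^d\}$, and \eqref{onset} holds for $L^{\delta'}\le t\le T'$.
\item \cite[Theorem 8.1]{BGHS}, based on Bourgain's work \cite{Bo}. For $1\le t\le L^{d-\delta'}$, uniformly in $k$,
\[
L^{-2d}\sum_{k_1,k_3\in\Z_L^d}W_\phi\Big|\frac{\sin\pi t\Omega}{\pi\Omega}\Big|^2=\int W_\phi\Big|\frac{\sin\pi t\Omega}{\pi\Omega}\Big|^2dk_1dk_3+O(tL^{-\theta}).
\]
\end{enumerate}

\subsection{The parameters}
By conservation of mass, \eqref{onset} is unaffected if $E$ is modified by an event of probability $O(L^{-M})$ for every $M$. In view of (A) with $\delta'=\delta/2$, it suffices to prove existence on $[0,T]$, and \eqref{onset} at $t=T$, uniformly for
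\[
L^{1-\delta/2}\alpha^{-1}\le T\le T_* .
\]
Fix such a $T$, so that $L^2\le T\le\min\{L^4,L^d\}$, and set
\[
h=\alpha TL^{-d},\qquad \eps=\alpha\sqrt T,\qquad s=hL^{d-1},\qquad \eta=hL^{d/2},\qquad \mu=L^{-\delta/2}.
\]
Thus $\eps^2=T/2\tau$, and $s=\alpha T/L$ is the factor which makes the tree expansion diverge. The bounds on $T$ say that $s\ge\mu$, that $s\eps^2$ and $s\eta$ are at most $L^{-2\delta}$, and that $\eta^2/\eps^2=T/L^d\le\mu^2$. Since $shL=\eta^2$, we obtain
\begin{equation}\label{param}
\max\{\eps,\,s\eps^2,\,s\eta\}\le\mu,\qquad hL\le\eta\le\mu\eps,\qquad hL\le\mu\eps^2 .
\end{equation}

Let $R=L^\kappa$, $I=\Z_L\cap[-R,R]$, $\ell=\#I\prec L$ and $\Lambda=I^d$. Take a smooth real cutoff $\chi$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$, and put
\[
\tilde\phi(k)=\chi(k/\sqrt R)^2\phi(k),\qquad z_k=\tilde\phi(k)^{1/2}\zeta_k\quad(k\in\Lambda).
\]
In every Schwartz seminorm, $\tilde\phi-\phi$ is smaller than any power of $L$.

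\section{The axial interactions and the formal time scales}\label{formal}

\subsection{Splitting the nonlinearity}
In Sections \ref{formal}--\ref{bounds} we rescale $[0,T]$ to $[0,1]$ and study the truncated system
\begin{equation}\label{galerkin}
\dot a_k=ih\sum_{\substack{k_1,k_2,k_3\in\Lambda\\k_1-k_2+k_3=k}}e(-T\Omega t)\,a_{k_1}\overline{a_{k_2}}a_{k_3},\qquad k\in\Lambda,\qquad a(0)=z .
\end{equation}
With $r=k-k_3$ and $r'=k-k_1$ one has $\Omega=2\sum_j\beta_jr^jr'^j$. Let $B$ be the union of the coordinate axes. An interaction is \emph{regular} if $r,r'\notin B$, and \emph{doubly axial} if $r,r'\in B$. Let $\cC^{\rm reg}$ and $\cC^{\rm ax}$ be $h$ times the corresponding parts of the sum in \eqref{galerkin}, and let $\cC=\cC^{\rm reg}-\cC^{\rm ax}$.

For $f\in\C^\Lambda$, let $f^{[j]}$ be the $\ell\times\ell^{d-1}$ matrix obtained by taking $k^j$ as the row index. An $I\times I$ matrix \emph{attached to the $j$-th axis} acts on $f$ by left multiplication of $f^{[j]}$. Put
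\[
G_j(f,f')=f^{[j]}(f'^{[j]})^*,\qquad D_j=\E\,G_j(z,z).
\]
The matrix $D_j$ is diagonal. For an $I\times I$ matrix $X$, define $\HH_j[X]$, attached to the $j$-th axis, to be zero on the main diagonal, and for $r\ne0$ to have the entries
\begin{equation}\label{defH}
\HH_j[X]_{m'+r,m'}=h\sum_{m}e\big((\theta_m-\theta_{m'})t\big)X_{m+r,m},\qquad\theta_m=T\beta_j\big((m+r)^2-m^2\big).
\end{equation}
It is Hermitian if $X$ is. By inclusion--exclusion on the conditions $r\in B$ and $r'\in B$, the system \eqref{galerkin} reads
\begin{equation}\label{split}
\dot a=2ih\|a\|^2a+2i\sum_j\HH_j[G_j(a,a)]\,a+i\,\cC(a,a,a).
\end{equation}
The first term only produces a global phase.

Suppose now that $\dot a=2i\sum_j\HH_ja+i\cC(a,a,a)+\mathcal E$, with arbitrary Hermitian matrices $\HH_j$ attached to the axes. For $j'\neq j$, the matrix $\HH_{j'}$ multiplies $a^{[j]}$ on the right by a Hermitian matrix, so it does not contribute to $\partial_tG_j(a,a)$. Hence
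\begin{equation}\label{Geq}
\partial_tG_j(a,a)=2i[\HH_j,D_j]+F_j(a,\HH)+G_j(\mathcal E,a)+G_j(a,\mathcal E),
\end{equation}
where
\[
F_j(a,\HH)=2i[\HH_j,G_j(a,a)-D_j]+iG_j(\cC(a,a,a),a)-iG_j(a,\cC(a,a,a)).
\]
The term $2i[\HH_j,D_j]$ has relative size $s$, and is the one we shall resum.

\subsection{A heuristic for the time $L^{1/2}\alpha^{-3/2}$}
This subsection is formal and is not used later. Return to the original time, fix $m\ne m'$, and let $w(p)$ be the coherent part of $a_{(m,p)}\overline{a_{(m',p)}}$, where $p\in\R^{d-1}$. Put $\psi(p)=\phi(m',p)-\phi(m,p)$. Keep the exactly resonant part of the potential, and represent the other interactions by a complex damping rate $\alpha^2\Gamma(p)$. This gives
\[
\partial_tw=\frac{2i\alpha}L\,\psi\int w\,dp-\alpha^2\Gamma w .
\]
Without damping, $\int w$ simply rotates, which is why the divergence at time $L/\alpha$ is harmless. But if $\int\psi=0$, then to leading order
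\[
\partial_t^2\int w=-\frac{2i\alpha^3}L\Big(\int\Gamma\psi\Big)\int w .
\]
Unless $\phi$ has some symmetry, this suggests growth on the time scale $L^{1/2}\alpha^{-3/2}$, which is shorter than $\tau$ exactly when $\gamma>1$.

\section{The resummed expansion}\label{expansion}

\subsection{Fields and potentials}
We first describe the time-independent objects from which the approximate solution is built. A \emph{cubic operation} is a map
\[
C(f_1,f_2,f_3)_k=h\sum_{k_1-k_2+k_3=k}c(k,k_1,k_2,k_3)\,f_{1,k_1}\overline{f_{2,k_2}}f_{3,k_3},
\]
with deterministic coefficients $|c|\le1$, supported where $T\Omega$ lies in some unit interval. We require that $c$ be supported either on regular interactions or on doubly axial ones. The \emph{weight} $|C|$ is $\eps$ in the first case and $hL$ in the second.

A \emph{transfer map} is a deterministic linear map $\cR$ on $I\times I$ matrices which preserves each diagonal, annihilates the main one, and satisfies $\|\cR Y\|_{\HS}\le h\|Y\|_{\HS}$.

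\emph{Fields} and \emph{potentials} are polynomials in $z,\bar z$, defined recursively. The fields are $z$, $C(f_1,f_2,f_3)$ and $Hf$, where $f,f_i$ are fields and $H$ is a potential. The \emph{outer operations} of a field are the cubic operations and the multiplications by potentials which occur in it, other than those inside a potential. The potentials attached to the $j$-th axis are the matrices $\cR Y$, with $Y$ of one of three types:
\begin{enumerate}[(i),leftmargin=*]
\item $Y=G_j(z,z)$;
\item $Y=H(G_j(z,z)-D_j)$ or $(G_j(z,z)-D_j)H$, with $H$ a potential attached to the same axis; this counts as one outer operation;
\item $Y=G_j(f_1,f_2)$, where $f_1,f_2$ are fields which have between them either at least two outer operations, or a single one which is cubic.
\end{enumerate}
The adjoint of a potential is a potential. The \emph{order} $o(\cdot)$ is the total number of operations, including those inside potentials. We give a potential the weight $|H|=\mu^{o(H)/3}$, and the multiplication by $H$ the weight $\eta|H|$. The weight $|f|$ of a field is the product of the weights of its outer operations. By \eqref{param}, $|f|\le\mu^{o(f)/3}$. Only orders bounded in terms of $N$ will occur.

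\subsection{Superpositions}
A function of $t\in[0,1]$ is a \emph{superposition} of the objects $Y_\omega$ if it equals $\int e(\nu_\omega t)Y_\omega\,d\m(\omega)$, with deterministic real frequencies $\nu_\omega$ and a deterministic complex measure $\m$. It is of \emph{class $\cA$} if $|\m|$ has mass $\prec1$. It is of \emph{class $\cB$} if $|\m|$ has mass $\prec L^4$ and
\[
\sup_{n\in\Z}|\m|\{|\nu_\omega-n|\le1\}\prec1 .
\]

Let $x\in\R$ and $|\varsigma|\le1$. After multiplication by a smooth cutoff equal to $1$ on $[0,1]$, the functions $e(\varsigma t)$ and $e(\varsigma t)\int_0^te((x-\varsigma)t')\,dt'$ have Fourier transforms bounded, respectively, by constant multiples of
\begin{equation}\label{kernel}
\jb\nu^{-2}\qquad\text{and}\qquad\jb x^{-1}\big(\jb\nu^{-2}+\jb{\nu-x}^{-2}\big).
\end{equation}
This gives three rules.
\begin{itemize}[leftmargin=*]
\item A product of superpositions of class $\cA$ with one of class $\cB$ is of class $\cB$.
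\item The integral from $0$ to $t$ of a superposition of class $\cB$ is of class $\cA$, because $\int\jb{\nu_\omega}^{-1}d|\m|\prec1$.
\item Applied to superpositions of fields of class $\cA$, the maps $\cC^{\rm reg}$ and $\cC^{\rm ax}$ give superpositions of fields of class $\cB$. To see this, split the sum according to the integer part of $T\Omega$, which takes $\prec L^4$ values, and apply \eqref{kernel} to the fractional part.
\end{itemize}

\subsection{The linearized Hartree equation}
The next lemma is the resummation. Its point is that no factor $s$ is lost.

\begin{lemma}\label{resolvent}
Let $F$ be a superposition of class $\cB$ of matrices $Y_\omega$, and let
\begin{equation}\label{hartree}
\dot X=2i\big[\HH_j[X],D_j\big]+F,\qquad X(0)=Y_0 .
\end{equation}
Then $\HH_j[X]$ is a superposition of class $\cB$ of matrices of the form $\cR Y_0$ and $\cR Y_\omega$, where the $\cR$ are transfer maps. It is Hermitian if $Y_0$ and $F$ are.
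\end{lemma}

\begin{proof}
The last statement follows from uniqueness. The equation acts on each diagonal separately. Fix $r\ne0$ and let $y_m=e(\theta_mt)X_{m+r,m}$. Then
\[
\dot y=2\pi i(\Theta+c\mathbf 1^{\mathsf T})y+\big(e(\theta_mt)F_{m+r,m}\big)_m,
\]
where $\Theta=\operatorname{diag}(\theta_m)$ and $c_m=\frac h\pi\big((D_j)_{m,m}-(D_j)_{m+r,m+r}\big)$. The vector $c$ is real. Since $\tilde\phi$ is smooth and decays rapidly, $|c_m|\le c_*$, where $c_*$ is a constant multiple of $s|r|$. The $\theta_m$ form an arithmetic progression of step
\[
\Delta=\Delta_0L|r|,\qquad\Delta_0=2T\beta_jL^{-2}\ge2 ,
\]
and $c_*/\Delta\lesssim\alpha$.

\smallskip
\noindent\emph{Step 1: the spectrum.} Put $\mathfrak D(\xi)=1-\sum_mc_m/(\xi-\theta_m)$. Then
\[
\det(\xi-\Theta-c\mathbf 1^{\mathsf T})=\mathfrak D(\xi)\prod_m(\xi-\theta_m),\qquad
\big[\mathbf 1^{\mathsf T}(\xi-\Theta-c\mathbf 1^{\mathsf T})^{-1}\big]_m=\frac1{(\xi-\theta_m)\mathfrak D(\xi)} .
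\]
On the circle $|\xi-\theta_m|=4c_*$ we have $|\mathfrak D-1|\le\frac14+O(\alpha\log L)$. By Rouch\'e's theorem each of these disjoint circles encloses exactly one eigenvalue $\tilde\theta_m$. It is real, since the matrix is real. On the circles $|\xi-\theta_{m''}|=\Delta/4$ we have $\mathfrak D=1+O(\alpha\log L)$. Integrating over them, we find
\[
\big[\mathbf 1^{\mathsf T}e^{2\pi it(\Theta+c\mathbf 1^{\mathsf T})}\big]_m=\sum_{m''}\varrho_{m''m}\,e(\tilde\theta_{m''}t),\qquad
\varrho_{m''m}=\delta_{m''m}+O\Big(\frac{\alpha\log L}{\jb{L(m-m'')}}\Big).
\]

\smallskip
\noindent\emph{Step 2: sorting the frequencies.} By \eqref{defH} and Duhamel's formula, the contribution of $F$ to $\HH_j[X]_{m'+r,m'}$ is
\[
h\sum_{m,m''}\varrho_{m''m}\int d\m(\omega)\,(Y_\omega)_{m+r,m}\;e\big((\tilde\theta_{m''}-\theta_{m'})t\big)\int_0^te\big((\nu_\omega+\theta_m-\tilde\theta_{m''})t'\big)\,dt' .
\]
Define integers $J,J',b$ and $\varsigma\in[0,1)$ by
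\[
\theta_{m''}-\theta_{m'}=\Delta_0J,\qquad\theta_m-\theta_{m''}=\Delta_0J',\qquad\tilde\theta_{m''}-\theta_{m''}=b+\varsigma .
\]
Then $|J|,|J'|\lesssim\ell^2$ and $|b|\lesssim1+sR\prec\Delta_0$. Note that $\Delta_0$ does not depend on $r$. The numbers $\nu_0=\Delta_0J+b$ therefore form a family of cardinality $\prec L^4$, with $\prec1$ members in each unit interval. Also $|\varrho_{m''m}|\prec\jb{J'}^{-1}$, because $L|m-m''|\ge|J'|/\ell$ and $\alpha L\le1$.

Fix $(J,J',b)$. On each diagonal, $m'$ determines $m''$ and $m$ injectively, so the corresponding terms define a weighted shift along that diagonal. Their time dependence is
\[
e(\nu_0t)\,e(\varsigma t)\int_0^te((x-\varsigma)t')\,dt',\qquad x=\nu_\omega+\Delta_0J'-b .
\]
By \eqref{kernel}, we obtain a superposition of matrices $\cR Y_\omega$. The mass it gives to frequencies within distance $1$ of $n$ is
\[
\prec\sum_{J'}\frac1{\jb{J'}}\sum_{J,b}\int\frac1{\jb x}\Big(\frac1{\jb{n-\nu_0}^{2}}+\frac1{\jb{n-\nu_0-x}^{2}}\Big)d|\m|
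\prec\sum_{J'}\frac1{\jb{J'}}\sum_{J,b}\frac1{\jb{n-\nu_0}}\prec1 .
\]
Its total mass is $\prec\#\{(J,b)\}\prec L^4$. The contribution of $Y_0$ has time dependence $e(\nu_0t)e(\varsigma t)$, and the first bound in \eqref{kernel} treats it in the same way.
\end{proof}

\subsection{The iteration}
Let $a^0=z$, and let $\HH_j^0=\HH_j[X^0_j]$, where $X_j^0$ solves \eqref{hartree} with $F=0$ and $Y_0=G_j(z,z)-D_j$. Given $a^n$ and $\HH^n$, set
\[
a^{n+1}=z+\int_0^t\Big(2i\sum_j\HH_j^na^n+i\,\cC(a^n,a^n,a^n)\Big)dt',\qquad\HH_j^{n+1}=\HH_j[X_j^{n+1}],
\]
where $X_j^{n+1}$ solves \eqref{hartree} with $F=F_j(a^n,\HH^n)$ and the same $Y_0$. These formulas make sense for every $z\in\C^\Lambda$, the matrices $D_j$ being kept fixed.

\begin{lemma}\label{iteration}
For $n\le N+1$, $a^n$ is a superposition of fields of class $\cA$, and $\HH^n_j$ is a Hermitian superposition of potentials of class $\cB$. For $n\le N$, the differences $\partial_t(a^{n+1}-a^n)$ and $\HH_j^{n+1}-\HH_j^n$ are superpositions of class $\cB$ of objects of order at least $n+1$.
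\end{lemma}

\begin{proof}
We argue by induction, using the three rules and Lemma \ref{resolvent}. In $F_j$, write $G_j(a^n,a^n)-D_j$ as the sum of $G_j(z,z)-D_j$ and $G_j(a^n,a^n)-G_j(z,z)$. The first part gives potentials of type (ii). The second gives type (iii), because $HG_j(f_1,f_2)=G_j(Hf_1,f_2)$ and $G_j(f_1,f_2)H=G_j(f_1,H^*f_2)$. The terms containing $\cC$ also give type (iii). Finally, by multilinearity, each term of a difference at step $n$ contains a difference from step $n-1$ and at least one further operation.
\end{proof}

\section{Bounding the terms in the expansion}\label{bounds}

\subsection{Gaussian tools}
Let $g,g'$ be standard complex Gaussian vectors, independent of each other and of $z$. We recall three standard facts. All matrices below have size at most $L^{C_0}$.
\begin{enumerate}[(G1),leftmargin=*]
\item \emph{Comparison} \cite{LT}. If $S$ and $X$ are deterministic real-linear maps, with $X$ valued in a normed space, then $\|X(Sg)\|_{L^p}\lesssim_p\|S\|\,\E\|X(g')\|$.
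\item \emph{The Maurey--Pisier inequality} \cite{Pi}. If $P$ is a polynomial in $z,\bar z$ with values in a normed space, then $\|P-\E P\|_{L^p}\lesssim\|DP(z)g\|_{L^p}$.
\item \emph{The noncommutative Khintchine inequality} \cite{HP}. Independent symmetrically distributed random matrices satisfy, for $p\ge2$,
\[
\Big\|\sum_rY_r\Big\|_{L^p}\lesssim_p\sqrt{\log L}\,\Big(\sum_r\|Y_r\|_{L^p}^2\Big)^{1/2}.
\]
Moreover, the matrix $\big(\sum_{q,q'}\mathbf T_{bcqq'}g_qg'_{q'}\big)_{b,c}$ has norm $\prec$ the largest norm of the four \emph{flattenings} of $\mathbf T$. These are the matrices obtained by joining each of $q,q'$ either to the row index $b$ or to the column index $c$.
\end{enumerate}
The inequality (G2) is usually stated for Gaussian variables. It applies to $z$ by the chain rule and (G1). Indeed, for both of our laws, $\zeta_k$ is the image of a Gaussian under a smooth map with bounded derivative.

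We refer to the arguments of the form $\langle C(f_1,f_2,f_3),f_0\rangle$ as its four \emph{legs}.

\begin{lemma}\label{twolegs}
Let $C$ be a cubic operation. If $g$ and $g'$ are inserted in two legs, the resulting form in the other two legs has norm $\prec|C|$.
\end{lemma}

\begin{proof}
Each flattening separates one index from three, or two from two. Any three indices determine the fourth. By Schur's test and Proposition \ref{counting}, the flattenings have norm $\prec hL^d/\sqrt T=\eps$ in the regular case, and $\prec hL$ in the doubly axial case. Apply (G3).
\end{proof}

\subsection{The main estimate}
We write $D$ for the derivative in $z$, acting on all of $\C^\Lambda$, and $D_k$ for the derivative in $z_k$. The \emph{direct derivative} $\partial$ is the derivative in $z$ with the outer potentials held fixed. Derivatives of matrices are measured with the Hilbert--Schmidt norm on the target.

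For the sake of the induction, we enlarge the class of fields. Some outer potentials $H$ may be replaced by deterministic matrices $\Xi$ supported on a single diagonal. In the weight, the factor $\eta|H|$ is then replaced by $\|\Xi\|$. The class of potentials is not enlarged.

\begin{proposition}\label{main}
The following bounds hold, uniformly in all deterministic coefficients.
\begin{enumerate}[\rm(a),leftmargin=*]
\item $\|\partial f\|\prec|f|$.
\item $\|X(f)\|\prec|f|\;\E\|X(g)\|$ for every deterministic real-linear matrix-valued map $X$.
\item If $f_1,f_2$ are inserted in two of the three arguments of a cubic operation $C$, the resulting operator $M(f_1,f_2)$ has norm $\prec|C||f_1||f_2|$.
\item $\|DH\|\prec\eta L^{-1/2}|H|$ and $\|H\|\prec\eta|H|$.
\item $\|D_kH\|\prec hL^{1/2}+\eps\eta L^{-1/2}$.
\end{enumerate}
\end{proposition}

One case in the proof of (d) needs a cancellation, which we isolate first.

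\begin{lemma}\label{special}
Let $C$ be a regular cubic operation. In $\langle C(z,z,z),z\rangle$, apply two matrices $\Xi,\Xi'$, each attached to some axis, either to two different legs or successively to the same leg. The resulting form in $(\Xi,\Xi')$ has norm
\[
\prec\eps L^{d/2}+hL^{(3d-3)/2}
\]
with respect to the Hilbert--Schmidt norms.
\end{lemma}

\begin{proof}
The form is multilinear in four copies of $z$. Apply (G2) repeatedly, each time conditionally on the Gaussian vectors already introduced. Expectations of odd degree vanish. We are left with three kinds of terms: the full expectation; the terms in which two copies of $z$ are replaced by independent Gaussians and the other two are averaged; and the term in which all four are replaced by independent Gaussians.

\smallskip
\noindent\emph{The full expectation.} Two copies of $z$ can be paired only if their indices agree and they lie on legs of opposite conjugation. The wave numbers of two such legs differ by $\pm r$ or $\pm r'$, which is not in $B$. But a matrix attached to an axis changes only one coordinate. So the two paired legs must carry both matrices, and these must be attached to different axes. This cannot hold for two disjoint pairs, and the full expectation vanishes.

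\smallskip
\noindent\emph{One pair.} Say that the axes are the first two, and that the paired copies have index $q$. Up to transposition, the form involves the entries $\Xi_{m,q^1}$ and $\Xi'_{m',q^2}$, with $m\ne q^1$ and $m'\ne q^2$. The Gaussians on the other two legs have indices $p,p'$ such that
\begin{gather*}
p-p'=\big(m-q^1,\ \pm(m'-q^2),\ 0,\dots,0\big),\\
\pm\Omega=\beta_1\big(m^2-(q^1)^2\big)\pm\beta_2\big(m'^2-(q^2)^2\big)-Q(p)+Q(p').
\end{gather*}
After summation over $q^3,\dots,q^d$, the coefficients are $O(h\ell^{d-2})$. Recall that $T\ge L^2$ and that $T\Omega$ lies in a unit interval. Hence, if $p$, $p'$ and one of the pairs $(m,q^1)$, $(m',q^2)$ are given, the other pair has $O(1)$ possible values.

Apply Schur's test, with rows indexed by $(m,q^1)$ and columns by $(m',q^2)$. If $p,p'$ are joined to the same side, the two counts are $O(1)$ and $O(\ell^{d+1})$. If they are joined to opposite sides, both counts are $O(\ell)$. By (G3), the norm is $\prec h\ell^{d-2}\ell^{(d+1)/2}\prec hL^{(3d-3)/2}$.

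\smallskip
\noindent\emph{Four independent Gaussians.} Condition on the Gaussians in two legs which carry no matrix. By Lemma \ref{twolegs} they define a matrix $K$ with $\|K\|\prec\eps$. If $\Xi$ and $\Xi'$ lie on different legs, the form is, up to conjugations,
\begin{equation}\label{Kform}
\sum_{k,k'}K_{kk'}(\Xi g)_k(\Xi'g')_{k'}=\sum K_{(n,p),(n',p')}\,\Xi_{nm}\,g_{(m,p)}\,\Xi'_{n'm'}\,g'_{(m',p')} .
\end{equation}
Here each wave number is split along the axis of the matrix acting on it, so that $p,p'\in I^{d-1}$. If the matrices lie on the same leg, the form is $\langle\Xi\Xi'g',Kg\rangle$. By (G1) we may then replace $K$ by $\|K\|$ times the identity, which is again a case of \eqref{Kform}.

Take $(n,m)$ as the row index and $(n',m')$ as the column index in \eqref{Kform}. Each flattening is a tensor product of a rearrangement of $K$ with two Kronecker symbols. A Kronecker symbol has norm $\sqrt\ell$ if its indices are on the same side, and $1$ otherwise.
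\begin{itemize}[leftmargin=*]
\item If the index of $g$ joins the rows and that of $g'$ the columns, the norm is $\ell\|K\|$.
\item If both join the same side, the rearrangement of $K$ stacks $\ell^{d-1}$ submatrices of $K$. The norm is at most $\sqrt\ell\,\ell^{(d-1)/2}\|K\|$.
\item In the last case we get an $\ell\times\ell$ array of transposed blocks of $K$, of norm at most $\ell\|K\|$.
\end{itemize}
By (G3), the form has norm $\prec\eps L^{d/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The law of $z$ is invariant under $z_k\mapsto e(\vartheta+k\cdot y)z_k$. This transformation multiplies $H_{mm'}$ by $e((m-m')y^j)$. It multiplies $f_k$ by $e(\vartheta+(k-r_f)\cdot y)$, where $r_f$ is a deterministic vector, equal to zero if no replacement was made. Since potentials vanish on the main diagonal,
\begin{equation}\label{symm}
\E f=0,\quad\E H=0,\quad\E f_kf'_{k'}=0,\quad\text{and}\quad\E f_k\overline{f'_{k'}}=0\ \text{ unless }k-k'=r_f-r_{f'} .
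\end{equation}

We argue by induction on the degree in $z$, using in (c) the sum of the two degrees. Assume all five statements in lower degree. Replacing a potential by a deterministic matrix lowers the degree.

\smallskip
\noindent\emph{Step 1: the replacement principle.} Let $H$ satisfy (d). Let $P(\Xi)$ be a matrix which depends on $z$, and real-linearly on $\Xi$. Suppose that $\|P(\Xi)\|\prec c\|\Xi\|$ for every deterministic $\Xi$ supported on one diagonal. Then
\begin{equation}\label{replace}
\|P(DH\,g)\|\prec c\,\eta|H| .
\end{equation}
Indeed, apply (G1) conditionally on $z$. This replaces $DH\,g$ by $\|DH\|\,\Xi$, where $\Xi$ is an independent $\ell\times\ell$ Gaussian matrix. Its $2\ell-1$ diagonals $\Xi_r$ are independent and symmetrically distributed, and $\|\Xi_r\|\prec1$. So (G3) gives $\|P(\Xi)\|\prec c\sqrt\ell$, and \eqref{replace} follows.

\smallskip
\noindent\emph{Step 2: proof of} (a). The operator $\partial f$ is a sum over the occurrences of $z$ outside the potentials. Each term is a product of multiplications by matrices and of operators as in (c), all of lower degree. Multiplying their bounds gives $|f|$.

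\smallskip
\noindent\emph{Step 3: proof of} (b). Let $H_1,H_2,\dots$ be the occurrences of outer potentials in $f$, and let $f[\Xi]_\iota$ be the result of replacing $H_\iota$ by $\Xi$. By \eqref{symm} and (G2), it suffices to bound
\[
X(\partial f\,g)+\sum_\iota X\big(f[DH_\iota\,g]_\iota\big).
\]
For the first term use (G1) and (a). For the others use \eqref{replace}, whose hypothesis is (b) in lower degree.

\smallskip
\noindent\emph{Step 4: proof of} (c). By \eqref{symm}, the matrix $\E M(f_1,f_2)$ is either zero or a weighted shift on $\C^\Lambda$. By (b) we have $|f_{i,k}|\prec|f_i|$. Proposition \ref{counting} then bounds the entries of this shift, and so its norm, by $\prec|C||f_1||f_2|$.

Now apply (G2) to $M-\E M$. The terms in which a potential is differentiated are bounded by \eqref{replace} and (c) in lower degree. There remain $M(\partial f_1\,g,f_2)$ and the symmetric term. Conditionally on $z$, (G1) bounds the former by $\|\partial f_1\|\,\E_g\|M(g,f_2)\|$. For fixed $g$, apply (b) to $f_2$. We get the bound $|f_1||f_2|\,\E\|M(g,g')\|$, and Lemma \ref{twolegs} concludes.

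\smallskip
\noindent\emph{Step 5: proof of} (d). We record three consequences of what is already known. From (b) and the norm of a rectangular Gaussian matrix,
\begin{equation}\label{unfold}
\|f^{[j]}\|\prec L^{(d-1)/2}|f| .
\end{equation}
The map $\Xi\mapsto f[\Xi]_\iota$ applies $\Xi$ to a subfield, and then applies operators as in Step 2. Therefore
\begin{equation}\label{insert}
\sup_{\|\Xi\|_{\HS}\le1}\|f[\Xi]_\iota\|\prec L^{(d-1)/2}\frac{|f|}{\eta|H_\iota|} .
\end{equation}
Finally,
\begin{equation}\label{wishart}
\|G_j(z,z)-D_j\|\prec L^{d/2}.
\end{equation}
This follows from (G2) and \eqref{unfold}: given $z$, the matrix $G_j(g,z)$ has the law of an $\ell\times\ell$ Gaussian matrix times $G_j(z,z)^{1/2}$.

Let $H=\cR Y$ have $n$ outer operations, and let $\varpi$ be the product of their weights. Then $\varpi\le|H|$, and $\varpi\le\eps$ if $n\ge1$. By the chain rule,
\begin{equation}\label{chain}
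DH=\cR\,\partial Y+\sum_\iota\Phi_\iota\,DH_\iota,\qquad\text{where }\Phi_\iota(\Xi)=\cR\big(Y[\Xi]_\iota\big).
\end{equation}
We claim that
\begin{equation}\label{claim}
\|\cR\,\partial Y\|\prec\eta L^{-1/2}\varpi,\qquad\|\Phi_\iota\|_{\HS\to\HS}\prec\frac{|H|}{|H_\iota|}=\mu^{n/3}\prod_{\iota'\ne\iota}|H_{\iota'}| .
\end{equation}
For each of the three types, the first bound follows from (a), \eqref{unfold}, (d) in lower degree, and $hL^{(d-1)/2}=\eta L^{-1/2}$.

We turn to the second. In type (ii), \eqref{wishart} gives $\|\Phi_1\|\prec hL^{d/2}=\eta\le\mu$. In type (iii), \eqref{unfold} and \eqref{insert} give
\[
\|\Phi_\iota\|\prec s\,\varpi'\prod_{\iota'\ne\iota}|H_{\iota'}| .
\]
Here $\varpi'$ is a product of $n-1$ factors $\eps$, $hL$ or $\eta$, one for each of the other outer operations, and $n\ge2$. We use \eqref{param} in each of the following cases.
\begin{itemize}[leftmargin=*]
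\item If $n\ge3$, then $s\varpi'\le s\eps^2\mu^{n-3}\le\mu^{n-2}\le\mu^{n/3}$.
\item If $n=2$ and the other operation is a potential or is doubly axial, then $s\varpi'\le s\eta\le\mu$.
\item If $n=2$ and the other operation is regular, we argue differently. We have $\langle G_j(f_1,f_2),\Xi'\rangle_{\HS}=\langle f_1,\Xi'f_2\rangle$. So, up to conjugation and adjoints, $\langle Y[\Xi]_\iota,\Xi'\rangle_{\HS}$ is one of the forms in Lemma \ref{special}. Hence
\[
\|\Phi_\iota\|\prec h\eps L^{d/2}+h^2L^{(3d-3)/2}=\eps\eta+s\eta L^{-1/2}\lesssim\mu .
\]
\end{itemize}
This proves \eqref{claim}, and with \eqref{chain} the bound on $DH$. Since $\E H=0$, (G2) and (G1) give $\|H\|\prec\eta L^{-1/2}|H|\sqrt\ell$, which completes (d).

\smallskip
\noindent\emph{Step 6: proof of} (e). In type (i), $\|D_kY\|$ is at most twice the length of one column of $z^{[j]}$, which is $\prec L^{1/2}$. In the other types, use \eqref{chain} and \eqref{claim}, with $\varpi\le\eps$, $\|\Phi_\iota\|\prec1$ and (e) in lower degree.
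\end{proof}

\subsection{The approximate solution}
Define
\[
\tilde a(t)=e^{2ih\|z\|^2t}a^N(t),\qquad v(t,x)=L^{-d/2}\sum_{k\in\Lambda}\tilde a_k(t/T)\,e(k\cdot x+tQ(k))\quad(0\le t\le T).
\]

\begin{corollary}\label{approx}
If $N$ is large enough, $\tilde a$ solves \eqref{galerkin} up to an error $\tilde{\mathcal E}$, with $\tilde a(0)=z$ and
\[
\sup_t\big(\|\tilde{\mathcal E}\|+\|D\tilde{\mathcal E}\|\big)\prec L^{-A},\qquad\sup_t\|D\tilde a\|\prec L^{C_0},\qquad\|v\|_{L^\infty_{t,x}}\prec1 .
\]
\end{corollary}

\begin{proof}
By Proposition \ref{main} and \eqref{insert},
\[
\|f\|+\|Df\|\prec L^{d/2}|f|,\qquad\|H\|_{\HS}+\|DH\|\prec L|H| .
\]
This gives the bound on $D\tilde a$. Call a function \emph{negligible} if both it and its $z$-derivative are $\prec L^{C_0}\mu^{N/3}$, with the supremum in $t$ taken inside the moments. By Lemma \ref{iteration}, $\mathcal E=\partial_t(a^N-a^{N+1})$ and $\HH_j^{N+1}-\HH_j^N$ are negligible. By construction,
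\[
\dot a^N=2i\sum_j\HH^N_ja^N+i\,\cC(a^N,a^N,a^N)+\mathcal E .
\]
Subtracting the equation for $X_j^{N+1}$ from \eqref{Geq}, we get
\[
\partial_t\big(G_j(a^N,a^N)-D_j-X_j^{N+1}\big)=2i[\HH_j^N-\HH_j^{N+1},D_j]+G_j(\mathcal E,a^N)+G_j(a^N,\mathcal E).
\]
The expression in parentheses vanishes at $t=0$, so it is negligible. Hence $\HH_j[G_j(a^N,a^N)]-\HH_j^N$ is negligible. Next, $\langle\cC(a,a,a),a\rangle$ is real, so $\|a^N\|^2-\|z\|^2$ is negligible too. Comparing with \eqref{split}, we conclude that $\tilde{\mathcal E}$ is negligible, and we choose $N$ accordingly.

Finally, let $f$ be a field. By (b), at each point $(t,x)$, the free wave $L^{-d/2}\sum_kf_ke(k\cdot x+tQ(k))$ and its first derivatives are $\prec|f|\le1$. The embedding $W^{1,p}\subset L^\infty$, with $p$ large, gives the same bound for its supremum over $[0,T]\times\mathbb T^d_L$. Since $a^N$ is of class $\cA$, the bound on $v$ follows.
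\end{proof}

\section{Deterministic stability}\label{stability}

We return to the original time and to the untruncated equation. Fix an integer $n_0>d/2$ depending only on $d$. The function $U=L^{d/2}u$ solves
\begin{equation}\label{Ueq}
(\partial_t+i\Delta_\beta)U=i\alpha|U|^2U,
\end{equation}
and $\|U(0)-v(0)\|_{H^{n_0}}\prec L^{-A}$. By Markov's inequality, this bound and those of Corollary \ref{approx} hold pointwise, with a loss $L^{C_N\kappa}$, outside an event of probability $O(L^{-M})$ for every $M$. We fix a realization outside that event.

\begin{proposition}\label{stable}
If $A$ is large enough, \eqref{NLS} has a smooth solution on $[0,T]$, and $\|U-v\|_{L^\infty H^{n_0}}\le L^{-A/2}$.
\end{proposition}

\begin{proof}
The polynomial $a^N_k$ has degree at most $C_N$, and in each of its monomials the signed sum of the indices is $k$. Moreover $z$ is supported in $|k|\le2\sqrt R$. So there is $R_1=C_N\sqrt R\ll R$ with two properties. First, $v$ has spectrum in $|k|\le R_1$. Second, $Dv(t)$ is \emph{banded}: it connects the modes $q$ and $k$ only if $\big||k|-|q|\big|\le R_1$. In particular the truncation is inactive on $v$. Thus $v$ solves \eqref{Ueq} up to an error of size $L^{C_0-A}$ in $H^{n_0}$, with spectrum in $|k|\le3R_1$.

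Consider the linearized equation
\begin{equation}\label{lin}
(\partial_t+i\Delta_\beta)w=\mathcal Lw+F,\qquad\mathcal Lw=i\alpha(2|v|^2w+v^2\bar w),
\end{equation}
on any interval $[0,T_1]\subset[0,T]$. Put $\mathcal M=\|w\|_{L^\infty L^2}$ and $\mathcal D=\|w(0)\|_{L^2}+\|F\|_{L^1L^2}$. The main task is to show that
\begin{equation}\label{linbound}
\mathcal M\le L^{C_0}\mathcal D .
\end{equation}

\smallskip
\noindent\emph{Step 1: low frequencies.} Let $P$ be the projection onto the modes in $\Lambda$, and let $S(t)$ be the propagator of $(\partial_t+i\Delta_\beta)w=P\mathcal Lw$ on the range of $P$. This finite-dimensional system is Hamiltonian. Hence $S^{-1}=-iS^{\mathsf T}i$, where the transpose refers to the real inner product, and $\|S^{-1}\|=\|S\|$.

By Corollary \ref{approx}, $Dv(t)$ solves the same system up to an error of norm $L^{C_0-A}$, and $Dv(0)$ is the identity. Therefore
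\[
Dv(t)=S(t)\Big(1+O\big(L^{C_0-A}\sup_{t'\le t}\|S(t')\|\big)\Big).
\]
A continuity argument gives $\|S\|\le2\|Dv\|\le L^{C_0}$, and then $\|S-Dv\|\le L^{C_0-A}$. So $S(t)S(t')^{-1}$ has norm at most $L^{C_0}$, and is banded of width $2R_1$ up to an error $L^{C_0-A}$.

Now $Pw$ solves the truncated system with the forcing $PF+P\mathcal L(1-P)w$. The last term has spectrum in $|k|\ge R-2R_1$, and the banded part of the propagator cannot move it into $|k|\le R/2$. By Duhamel's formula,
\begin{equation}\label{low}
\|P_{\le R/2}w\|_{L^\infty L^2}\le L^{C_0}\big(\mathcal D+L^{-A}\mathcal M\big).
\end{equation}

\smallskip
\noindent\emph{Step 2: high frequencies.} We have
\[
\frac d{dt}\|w\|_{L^2}^2=2\operatorname{Re}\Big(i\alpha\int v^2\bar w^2\Big)+2\operatorname{Re}\int F\bar w .
\]
Let $w_+=P_{>R/4}w$. The difference $\int v^2(\bar w^2-\bar w_+^2)$ involves only $P_{\le R/2}w$, and is controlled by \eqref{low}. The remaining term is non-resonant. For $v_1,v_2$ with spectrum in $|k|\le3R_1$, and $w_1,w_2$ with spectrum in $|k|>R/4$, define
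\[
\mathfrak B(v_1,v_2,w_1,w_2)=\int_0^\infty\!\!\int(e^{\sigma Q}v_1)(e^{\sigma Q}v_2)\,\overline{(e^{-\sigma Q}w_1)(e^{-\sigma Q}w_2)}\,dx\,d\sigma,
\]
where $Q$ acts as a Fourier multiplier. Bernstein's inequality gives $\|e^{\sigma Q}v_i\|_\infty\le e^{C_0R_1^2\sigma}\|v_i\|_\infty$, whereas $\|e^{-\sigma Q}w_i\|_2\le e^{-R^2\sigma/16}\|w_i\|_2$. Hence
\[
|\mathfrak B|\lesssim\|v_1\|_\infty\|v_2\|_\infty\|w_1\|_2\|w_2\|_2 .
\]
The symbol of $\mathfrak B$ is the reciprocal of the resonance function. Consequently $\frac d{dt}\mathfrak B(v,v,w_+,w_+)$ equals $-2\pi i\int v^2\bar w_+^2$, plus the four terms in which $\partial_t+i\Delta_\beta$ is applied to one argument. We insert the equations for $v$ and $w$ in these terms and integrate in time. This gives
\[
\alpha\Big|\int_0^t\!\!\int v^2\bar w_+^2\Big|\le L^{C_N\kappa}(\alpha+\alpha^2T)\mathcal M^2+L^{C_0-A}\mathcal M^2+L^{C_0}\mathcal D\mathcal M .
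\]
Since $\alpha^2T=\eps^2\le\mu^2$, the coefficient of $\mathcal M^2$ is small. Together with \eqref{low}, this proves \eqref{linbound}.

\smallskip
\noindent\emph{Step 3: the nonlinear equation.} A spatial derivative of $w$ solves \eqref{lin}, with an additional forcing bounded by $L^{C_0}$ times derivatives of lower order. By induction, \eqref{linbound} holds with $H^{n_0}$ in place of $L^2$. Now $H^{n_0}(\mathbb T^d_L)$ is an algebra, uniformly in $L$. As long as $w=U-v$ exists and has norm at most $1$, it therefore satisfies
\[
\|w\|_{L^\infty H^{n_0}}\le L^{C_0}\big(L^{-A}+\|w\|^2_{L^\infty H^{n_0}}\big).
\]
Local well-posedness in $H^{n_0}$, a continuity argument and persistence of regularity complete the proof.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Existence was proved in Proposition \ref{stable}. It remains to obtain \eqref{onset} at time $T$, that is, with an error $O(L^{-\theta}\eps^2)$. Below, the iterates are evaluated at the rescaled time $1$.

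\begin{enumerate}[1),leftmargin=*]
\item \emph{Passing to the approximate solution.} We have $\eps^2\ge L^{-2d}$. For $A$ large, Proposition \ref{stable} and conservation of mass allow us to replace $\E[|a_k(T)|^2\mathbf 1_E]$ by $\E|a_k^N|^2$. For $k\notin\Lambda$, all terms of \eqref{onset} are smaller than any power of $L$, so we assume $k\in\Lambda$.

\item \emph{Discarding higher order terms.} Write $a^N=z+b^1+b^2+b'$, where $b^1$ and $b^2$ are the terms made of exactly one and exactly two copies of $\cC^{\rm reg}$, and no other operation. The rest $b'$ is a superposition of class $\cA$ of two kinds of fields: those of the form $Hz$, which have weight at most $\eta$, and those of weight at most $\eps^3+\eps\eta+hL$. By Proposition \ref{main}(b), we have $|f_k|\prec|f|$.

The correlation of $z_k$ with $Hz$ needs a better bound. Since $H$ vanishes on the main diagonal, $(Hz)_k$ depends on $z_k$ only through $H$, and it involves a single column of $z^{[j]}$. Apply the Poincar\'e inequality in the variable $z_k$ alone, and then Proposition \ref{main}(e):
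\[
\big|\E\,\overline{z_k}(Hz)_k\big|\lesssim\|D_k(Hz)_k\|_{L^2(\mathbb P)}\prec L^{1/2}\big(hL^{1/2}+\eps\eta L^{-1/2}\big)=hL+\eps\eta .
\]
Also $\E\,\overline{z_k}b^1_k=0$, since regular interactions have $r,r'\ne0$. By \eqref{param},
\[
\Big|\E|a_k^N|^2-\tilde\phi(k)-\E|b^1_k|^2-2\operatorname{Re}\E\,\overline{z_k}b^2_k\Big|\prec\eps^3+\eps\eta+hL\lesssim\mu\eps^2 .
\]

\item \emph{Pairing.} Let $\mathcal K=\big|\int_0^1e(T\Omega t)\,dt\big|^2$, and note that $\mathcal K=2\operatorname{Re}\int_0^1\!\int_0^te(T\Omega(t'-t))\,dt'dt$. In a regular interaction, neither $k_1$ nor $k_3$ equals $k$ or $k_2$. This leaves only the following pairings.

In $\E|b^1_k|^2$, the two triples $(k_1,k_2,k_3)$ must agree up to the exchange of $k_1$ and $k_3$. They contribute $2h^2\sum\tilde\phi_1\tilde\phi_2\tilde\phi_3\mathcal K$. In $2\operatorname{Re}\E\,\overline{z_k}b^2_k$, the inner interaction must use the same four wave numbers as the outer one, which can happen in two ways. According as $b^1$ is inserted at $k_1$, $k_2$ or $k_3$, the contribution is
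\[
-2h^2\sum\tilde\phi_0\tilde\phi_2\tilde\phi_3\mathcal K,\qquad2h^2\sum\tilde\phi_0\tilde\phi_1\tilde\phi_3\mathcal K,\qquad-2h^2\sum\tilde\phi_0\tilde\phi_1\tilde\phi_2\mathcal K .
\]
The coefficients are different when $k_1=k_3$ or $k_2=k$. There are $O(\ell^d)$ such terms, and they contribute $\prec h^2L^d=\eta^2$. The total is therefore $2h^2\sum W_{\tilde\phi}\,\mathcal K$, summed over regular interactions, up to an error $\prec\eta^2$.

We now restore the other interactions. If $r=0$ or $r'=0$, then $W_{\tilde\phi}=0$. If $r\ne0$ lies on the $j$-th axis, then $T\Omega=2T\beta_jr^jr'^j$ runs through a progression of step at least $2$ as $r'^j$ varies. So $\sum_{r'}\mathcal K\lesssim\ell^{d-1}$. These interactions, and the symmetric ones, again contribute $\prec\eta^2\le\mu^2\eps^2$. The truncation to $\Lambda$ is inactive on the support of $W_{\tilde\phi}$. Replacing $\tilde\phi$ by $\phi$, we arrive at
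\[
\E|a^N_k|^2=\phi(k)+\frac1{\tau L^{2d}}\sum_{k_1,k_3\in\Z_L^d}W_\phi\Big|\frac{\sin\pi T\Omega}{\pi\Omega}\Big|^2+O(L^{-\delta/4}\eps^2).
\]

\item \emph{Large box limit.} Since $T\le L^{d-\delta}$, (B) replaces the normalized sum by the corresponding integral, at the cost of $O(L^{-\theta}T/\tau)$.

\item \emph{Large time limit.} That integral equals $\int_{-T}^T(T-|\sigma|)\Psi(\sigma)\,d\sigma$, where $\Psi(\sigma)=\int W_\phi\,e(\sigma\Omega)\,dk_1dk_3$. As $\Omega$ is a non-degenerate quadratic form in $(r,r')\in\R^{2d}$, stationary phase gives $|\Psi(\sigma)|\lesssim\jb\sigma^{-d}$, uniformly in $k$. The integral is thus $T\,\mathcal T(\phi)(k)+O(1)$.
\end{enumerate}

Since $T\ge L^2$, this proves Theorem \ref{general}. Theorem \ref{intro} is the case $d=3$, $\alpha=\lambda^2L^{-3}$. \qed

\section{Number theoretic results}\label{numbers}

It remains to prove the lattice point bounds used in Section \ref{bounds}. The first bound for regular interactions is essentially in \cite[Section 8]{BGHS}. Bounds of the same strength as the second were obtained in \cite{CG2} for generic non-diagonal forms. For diagonal forms it is essential to remove the axes.

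\begin{proposition}\label{counting}
For almost every $\beta$ the following holds. Let $L^2\le T\le\min\{L^4,L^d\}$, and consider the interactions $(k,k_1,k_2,k_3)\in\Lambda^4$ for which $T\Omega$ lies in a given unit interval.
\begin{enumerate}[\rm(i),leftmargin=*]
\item If one wave number is fixed, there are $\prec L^{2d}/T$ regular interactions and $\prec L^2$ doubly axial ones.
\item If two wave numbers are fixed, there are $\prec L^d/\sqrt T$ regular interactions and $\prec L$ doubly axial ones.
\end{enumerate}
\end{proposition}

\begin{proof}
One wave number and $(r,r')$ determine the interaction. Two wave numbers fix one of $r$, $r'$ and $r\pm r'$. Since $B$ contains $\prec L$ relevant points, the doubly axial bounds follow.

By the Borel--Cantelli lemma, almost every $\beta$ satisfies, for each $\kappa>0$,
\begin{equation}\label{dioph}
|\beta\cdot n|\gtrsim|n|^{-(p-1)-\kappa}\quad\text{whenever $n\in\Z^d\setminus\{0\}$ has at most $p$ nonzero entries.}
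\end{equation}
Put $\sigma=L^2/T\le1$. We multiply all wave numbers by $L$, so that they become integer vectors of size $O(\ell)$.

\smallskip
\noindent\emph{Step 1: one wave number fixed.} We claim that the number of pairs of integer vectors $x,y$ of size $O(\ell)$, with $\sum_j\beta_jx^jy^j$ in a given interval of length $O(\sigma)$, is
\begin{equation}\label{pairs}
\prec L^d+L^{2d-2}\sigma\lesssim L^{2d}/T .
\end{equation}
Suppose that $n^j=x^jy^j$ is nonzero for exactly $p$ given indices $j$. Each other index contributes $O(\ell)$ choices. If $p\ge1$, then by \eqref{dioph} there are $\prec1+L^{2(p-1)}\sigma$ choices for $n$. By the divisor bound, each $n^j\ne0$ has $\prec1$ factorizations. Summing over $0\le p\le d$ gives \eqref{pairs}. Taking $(x,y)=(Lr,Lr')$ proves (i).

\smallskip
\noindent\emph{Step 2: $k_1,k_3$ fixed, or $k,k_2$ fixed.} The two cases are symmetric, so fix $k$ and $k_2$. The interaction is determined by $x=L(k_1-k_3)$, and $Q(x)$ lies in an interval of length $O(\sigma)$. Any two such vectors $x,\tilde x$ satisfy
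\[
\Big|\sum_j\beta_j(x^j-\tilde x^j)(x^j+\tilde x^j)\Big|\lesssim\sigma .
\]
By \eqref{pairs}, the square of their number is $\prec L^{2d}/T$.

\smallskip
\noindent\emph{Step 3: the other pairs.} Now $r$ or $r'$ is fixed, say $x=Lr$, and we count $y=Lr'$. Since $r\notin B$, we may assume $x^1x^2\ne0$. Fix $y^3,\dots,y^d$. Then $(y^1,y^2)$ lies in the intersection of a square of side $O(\ell)$ with a strip, in which $\beta_1x^1y^1+\beta_2x^2y^2$ varies by $O(\sigma)$. This set is convex and has area $O(\ell\sigma)$. Let $P$ be its number of lattice points, and assume $P\ge2$.

If these points are not collinear, Pick's theorem gives $P\lesssim1+\ell\sigma$. If they are collinear, they form a progression whose step $(w^1,w^2)\ne0$ satisfies
\[
|w|\lesssim\ell/P,\qquad|\beta_1x^1w^1+\beta_2x^2w^2|\lesssim\sigma/P .
\]
The vector $(x^1w^1,x^2w^2)$ is nonzero and has size $O(\ell^2/P)$. So \eqref{dioph} gives $P^2\prec L^2\sigma$. In both cases $P\prec1+L\sqrt\sigma$. The total count is $\prec L^{d-2}+L^d/\sqrt T$, and the second term dominates because $T\le L^4$.
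\end{proof}

\end{document}
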